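\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathrm{E}}
\newcommand{\bF}{\mathbb F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\pe}{\mathrel{{+}{=}}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Tr}{Tr}

\title{High Independence from a Fixed S-Box}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Block ciphers such as AES repeat one public round, made of small S-boxes and a linear map, and add a key between rounds. A basic question is whether such a cipher, given independent round keys, treats any $t$ inputs almost as a random permutation would. Liu, Tessaro, and Vaikuntanathan [CRYPTO'21] proved this for $t=2$ and left larger $t$ open. Later results for larger $t$ make the S-boxes random or delete most of the linear layers.

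We answer the question for every $t$, without changing the cipher. Take $n$-bit blocks made of at least three characters of at least three bits, the inverse S-box, and any invertible mixing matrix without zero entries. Then $O(tn+\log(1/\eps))$ rounds are $t$-wise independent up to a factor $1\pm\eps$, for all $t\le 2^n-2$. The hidden constant is absolute, the range of $t$ is the largest possible, and $\Omega(t)$ rounds are necessary. We also get a bound of $t\cdot n^{O(1)}$ rounds for the AES round function extended to any number of columns.

One step of the proof resembles tornado tabulation hashing, in which a chain of derived characters destroys the linear dependencies among the inputs.
\end{abstract}

\section{Introduction}

A block cipher is supposed to look like a random permutation. We cannot hope to prove this against all efficient attackers, but we can ask for an unconditional guarantee against attackers who see a bounded number of inputs. A cipher is \emph{almost $t$-wise independent} if it maps any $t$ distinct blocks to a nearly uniform tuple of distinct blocks. The case $t=2$ controls differential and linear cryptanalysis. Other attacks use more blocks: a boomerang uses four, and a differential of order $d$ uses $2^d$.

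There are good constructions designed to have this property \cite{Gowers,KNR}. The difficulty is to prove it for the designs that are in use. Most prominent are the \emph{substitution-permutation networks} (SPNs), which include AES \cite{DR}. Their only nonlinear part is one fixed public table, the S-box, and all randomness enters by adding round keys.

Liu, Tessaro, and Vaikuntanathan \cite{LTV} proved almost pairwise independence for concrete SPNs with independent round keys, and left open what happens for $t>2$. The results for larger $t$ that we know of all modify the cipher. They either replace each S-box by a secret random permutation \cite{MV,LPTV}, or run many S-box layers between consecutive linear layers so as to imitate one \cite{JLMPTV}.

In this paper we prove almost $t$-wise independence for the unmodified network, with a number of rounds that is linear in $t$. One step of our proof resembles the \emph{tornado tabulation} of Bercea, Beretta, Klausen, Houen, and Thorup \cite{BBKHT}. That hash function reaches full randomness by deriving new characters, each from the previous ones, until no linear dependency among the inputs is left. An SPN has no random tables, but we show that a chain of this kind can be built from its round keys, and that the chain can stand in for arbitrary tables.

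\subsection{Substitution-permutation networks}

\paragraph{The cipher.}
Characters come from the field $\Sigma=\bF_{2^b}$, and a \emph{block} is a vector $x\in\Sigma^c$. We write $n=bc$ and $N=2^n$, and we always assume $b\ge3$ and $c\ge3$. An \emph{S-box} is a permutation $S$ of $\Sigma$, and $\bar S$ applies it to all $c$ characters. The \emph{inverse S-box} is given by $S(0)=0$ and $S(a)=1/a$ for $a\ne0$. Given an invertible matrix $M\in\Sigma^{c\times c}$, one round is $R=M\bar S$. Let $\tau_K$ be the translation $x\mapsto x+K$. The $r$-round cipher is
\[
E_r=\tau_{K_r}R\,\tau_{K_{r-1}}\cdots R\,\tau_{K_0},
\]
where the round keys $K_0,\dots,K_r$ are independent and uniform in $\Sigma^c$.

\paragraph{Independence.}
There are $N^{\underline t}=N(N-1)\cdots(N-t+1)$ tuples of $t$ distinct blocks, and permutations act on them entry by entry. We call $E_r$ \emph{$(t,\eps)$-independent} if, for all such tuples $\mathbf x$ and $\mathbf y$,
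\[
\left|N^{\underline t}\cdot\Pr[E_r(\mathbf x)=\mathbf y]-1\right|\le\eps .
\]
This is stronger than closeness in statistical distance. It fixes the probability of every transcript of $t$ adaptive encryption and decryption queries up to a factor $1\pm\eps$. Hence no attacker with $t$ queries has advantage above $\eps$.

\subsection{Theoretical Results}

\begin{theorem}\label{thm:main}
Let $S$ be the inverse S-box, and let $M$ be invertible with no zero entry. For all $1\le t\le N-2$ and $0<\eps<1$, the cipher $E_r$ is $(t,\eps)$-independent whenever
\[
r\ge C\,(tn+\log(1/\eps)),
\]
where $C$ is an absolute constant.
\end{theorem}

The hypothesis holds for every MDS matrix, which is the standard choice of an optimal mixing layer. There is no condition relating $b$, $c$ and $t$. In particular, $t$ may be far larger than the S-box.

\medskip\noindent\textbf{A constant spectral gap.}
Let $\cH_t$ be the Euclidean space of real functions with sum zero on the tuples of $t$ distinct blocks. A permutation $g$ of the blocks acts on it isometrically by $(gw)(\mathbf x)=w(g^{-1}\mathbf x)$. Let $W_r$ be the average of the operator $E_r$ over the round keys. Our main technical result is the following.

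\begin{theorem}\label{thm:gap}
There is an absolute constant $\gamma>0$ such that, under the hypotheses of Theorem~\ref{thm:main}, the operator $W_3$ has norm at most $1-\gamma$ on $\cH_t$.
\end{theorem}

Theorem~\ref{thm:main} follows directly. A sum of two independent round keys is again uniform, so $W_{r+r'}=W_rW_{r'}$. Applying $W_r$ to the projection onto $\cH_t$ of the point mass at $\mathbf x$ gives
\begin{equation}\label{eq:pointwise}
\left|\Pr[E_r(\mathbf x)=\mathbf y]-1/N^{\underline t}\right|\le\norm{W_r}\le\norm{W_3}^{\lfloor r/3\rfloor}.
\end{equation}
It remains to multiply by $N^{\underline t}\le2^{tn}$.

\medskip\noindent\textbf{Other S-boxes and sparse mixing.}
The AES S-box composes the inverse with an $\bF_2$-affine map, and the AES matrix is sparse. Our second theorem allows both. Let $T$ be the group of translations of $\Sigma$. Call $S$ \emph{generating} if $T$ and $S^{-1}TS$ generate the alternating group $\Alt(\Sigma)$. Define a directed graph on the $c$ positions with an arc $l\to i$, for $l\ne i$, if there is a $j$ with
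\begin{equation}\label{eq:arcs}
M_{ij}(M^{-1})_{jl}\ne0\qquad\text{or}\qquad(M^{-1})_{ij}M_{jl}\ne0 .
\end{equation}
Call $M$ \emph{connected} if this graph is strongly connected.

\begin{theorem}\label{thm:sparse}
Let $S$ be generating and $M$ connected. For all $1\le t\le N-2$ and $0<\eps<1$, the cipher $E_r$ is $(t,\eps)$-independent whenever $r\ge C_b\,c^6(tn+\log(1/\eps))$, where $C_b$ depends only on $b$.
\end{theorem}

This covers the AES round function on a state with four rows and any number of columns.

\medskip\noindent\textbf{Lower bound.}
A counting argument shows that the dependence on $t$ is right.

\begin{proposition}\label{prop:lower}
If $E_r$ is $(t,\eps)$-independent for some $t\le N$ and $\eps<1$, then $t\le N-2$ and $r+1\ge(1-2/n)t$.
\end{proposition}

\medskip\noindent\textbf{What we do not prove.}
A factor $O(n)$ separates Theorem~\ref{thm:main} from this lower bound, and we do not treat $c=2$. Our constants are large and we have not computed them. The results are thus about how the design scales, and they say nothing about ten-round AES or about key schedules. Nor does limited independence imply computational pseudorandomness in general \cite{DPT}.

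\subsection{Techniques and relation to tornado tabulation}\label{sec:techniques}

Simple tabulation hashes $x$ to $\sum_iT_i[x_i]$, where the $T_i$ are random tables. It is fully random on a set of inputs unless the set contains a \emph{zero-set}, a nonempty subset whose hash values sum to zero whatever the tables are \cite{TZ}. Tornado tabulation \cite{BBKHT} appends derived characters, each computed from those before it. A zero-set must then survive every derived character, and the progress made by one character is inherited by the next. The second of our three steps resembles this mechanism, and we describe it in the terminology of \cite{BBKHT}.

\medskip\noindent\textbf{Cheap permutations.}
If $\norm{W_3}$ is close to $1$, then some unit vector is barely moved by any of four consecutive key additions. It is then barely moved by short products of them either. We call permutations with this property \emph{cheap}. The cipher need not ever execute these products, which is why we do not have to delete any linear layers. From the inverse S-box and $M$ we obtain cheap linear maps and a cheap multiplication gate.

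\medskip\noindent\textbf{A tornado without tables.}
Set aside two characters as accumulators, and let $x$ denote the rest of the block. Start with the translation that adds $1$ to an accumulator, and conjugate it repeatedly by multiplication gates. The resulting maps add to the accumulators the derived characters
\begin{equation}\label{eq:derived}
\tilde x_{-1}=0,\qquad\tilde x_0=1,\qquad\tilde x_i=h_i(x)\,\tilde x_{i-1}+\tilde x_{i-2}.
\end{equation}
Here each $h_i(x)=a_0+\sum_ja_jx_j^2$ is a very special simple tabulation function. Since $t$ is unrestricted, a zero-set may survive many derived characters. We therefore give it a \emph{depth}, and show that each new character lowers the depth except with probability $1/|\Sigma|$. From this we deduce that adding an \emph{arbitrary} table entry $f(x)$ to an accumulator is cheap.

\medskip\noindent\textbf{Full randomness.}
With arbitrary tables, we build a distribution of cheap permutations whose average shrinks every vector of $\cH_t$ by half. So our vector was not almost invariant after all.

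\medskip\noindent\textbf{Other ideas that we use.}
Passing from a product of projections to an almost invariant vector is standard; compare the detectability lemma \cite{AALV}. Building transpositions from inversions is due to Carlitz \cite{Carlitz}, and building products from inversions is Hua's identity. In the second step, we avoid paying for the length of the chain by comparing spectral masses. This is the method of Burger \cite{Burger} and Shalom \cite{Shalom} for relative property (T); see also \cite{KasLattices}. Choosing $h_i$ at random keeps its constant independent of $c$. Computing with borrowed bits follows \cite{BC,Barenco}. The last step follows Kassabov \cite{KasSym} in treating small representations by a direct mixing argument and large ones by Roichman's character bound.

\subsection{Relation to earlier work on block ciphers}

For concrete S-boxes, pairwise independence is proved in \cite{LTV}. Beyne, Leander, and Sch\"utt \cite{BLS} give much stronger pairwise bounds for AES-like ciphers. For $t=2$ these explicit bounds are more useful than ours. The paper \cite{LTV} also shows that key-alternating ciphers reach $t$-wise independence in about $t$ rounds for most choices of public permutations of the whole block. That argument does not exhibit such permutations.

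For independent secret random S-boxes and MDS mixing, Liu, Pelecanos, Tessaro, and Vaikuntanathan \cite{LPTV} need only $O(\min\{c,\log t\})$ rounds, for $t$ up to almost $2^{b/2}$. Each such round consumes about $cb2^b$ random bits. Jain et al.\ \cite{JLMPTV} show that about $b2^b$ alternations of inversion and key addition imitate a random S-box. This gives $t$-wise independence, again for $t$ up to about $2^{b/2}$, for a variant of the cipher with that many S-box layers between linear layers. Theorem~\ref{thm:main} keeps every linear layer, has no factor $2^b$, and holds for all $t$.

The round functions of AES and of related ciphers are known to generate the alternating group \cite{Wernsdorf,CDS}. Generation alone gives no polynomial bound on the number of rounds.

\subsection{Relation to random circuits and expanders}

Random reversible circuits become almost $t$-wise independent \cite{Gowers}, and the number of gates needed is now known to be nearly linear in $t$ \cite{GHP,CHHLMT}. There the gates are chosen at random, while an SPN is one fixed circuit. Kassabov \cite{KasSym} and Caprace and Kassabov \cite{CK} construct expanding generating sets of alternating groups, the latter from polynomial maps similar to our multiplication gates. Their generators are designed for the purpose, whereas ours are dictated by the cipher.

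\subsection{Paper Organization}

Section~\ref{sec:prelim} defines cheap permutations. Section~\ref{sec:arith} constructs the linear and multiplication gates. Section~\ref{sec:tornado} contains the argument with zero-sets and derived characters. Section~\ref{sec:full} completes the proof of Theorem~\ref{thm:gap}. Theorem~\ref{thm:sparse} is proved in Section~\ref{sec:sparse}, and the lower bound in Section~\ref{sec:lower}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Gates.}
All field arithmetic is in characteristic two. If $F$ does not depend on $x_i$, then $x_i\pe F(x)$ denotes the involution that adds $F(x)$ to character $i$ and leaves the others alone. We use the following gates.
\begin{itemize}
\item A \emph{row gate} is $x_i\pe\sum_{j\ne i}a_jx_j$.
\item A \emph{column gate} performs $x_j\pe a_jx_i$ for one $i$ and all $j\ne i$.
\item A \emph{product gate} is $x_i\pe x_j^2x_l$, with $i,j,l$ distinct.
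\item A \emph{lookup} is $x_i\pe f(x_I)$, where $i\notin I$, $|I|\le c-2$, and $f:\Sigma^I\to\Sigma$ is arbitrary. It is \emph{Boolean} if $f$ takes values in $\{0,a\}$ for some $a\in\Sigma$.
\end{itemize}
A \emph{layer} applies a permutation of $\Sigma$ to each character, possibly a different one in each position. Diagonal matrices are always taken to be invertible.

\paragraph{Cheap permutations.}
For a unit vector $w\in\cH_t$ and a permutation $g$, let $|g|_w=\norm{gw-w}$. Then
\begin{equation}\label{eq:rules}
|gg'|_w\le|g|_w+|g'|_w,\qquad|g^{-1}|_w=|g|_w,\qquad|g|_{hw}=|h^{-1}gh|_w .
\end{equation}
Given a parameter $\eta\ge0$, a family of permutations is \emph{cheap for $w$} if all its members have $|g|_w=O(\eta)$. Except in Section~\ref{sec:sparse}, all hidden constants are absolute. A product of $O(1)$ cheap permutations is cheap. The next lemma gives a way of reaching permutations that are not short products.

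\begin{lemma}\label{lem:bias}
Let $G$ be a group of permutations isomorphic to the additive group of all $p\times p'$ matrices over $\bF_2$. If the matrices of rank at most one are cheap for $w$, then $G$ is cheap for $w$.
\end{lemma}
\begin{proof}
Write $w=\sum_\chi w_\chi$, where $G$ acts on $w_\chi$ by the homomorphism $\chi:G\to\{\pm1\}$. The terms are orthogonal. Let $g=\mathbf a\mathbf a'^\top$ for independent uniform vectors $\mathbf a,\mathbf a'$. If $\chi\ne1$, then $\chi(g)=(-1)^{\mathbf a^\top B\mathbf a'}$ for a fixed matrix $B\ne0$, so $\Pr[\chi(g)=-1]\ge1/4$. Thus
\[
\E\,|g|_w^2=\sum_\chi4\Pr[\chi(g)=-1]\norm{w_\chi}^2\ge\norm{w-w_1}^2 .
\]
Hence $w$ is within $O(\eta)$ of $w_1$, which is fixed by all of $G$.
\end{proof}

\paragraph{An almost invariant vector.}
Call a permutation of $\Sigma$ \emph{short} if it is a product of $O(1)$ elements of $T\cup S^{-1}TS$, and also a product of $O(1)$ elements of $T\cup STS^{-1}$. For the inverse S-box the two conditions coincide.

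\begin{lemma}\label{lem:slow}
Suppose that $\norm{W_3}=1-\delta>0$ on $\cH_t$, and let $\eta=\sqrt\delta$. There is a unit vector $v\in\cH_t$ such that, with $u=\bar Sv$, all layers of short permutations are cheap for each of
\[
M^{-1}v,\qquad v,\qquad u,\qquad Mu .
\]
\end{lemma}
\begin{proof}
The average $P$ of all translations is an orthogonal projection, and $W_3=(PR)^3P$. Choose a unit vector $v_0=Pv_0$ with $\norm{W_3v_0}=1-\delta$. For $s\le3$ let $v_s=R^sv_0$ and $w_s=(PR)^sv_0$. Each $\norm{w_s}$ lies between $1-\delta$ and $1$, so
\[
\norm{Rw_{s-1}-w_s}^2=\norm{w_{s-1}}^2-\norm{w_s}^2\le2\delta .
\]
Therefore $\norm{v_s-w_s}\le3\sqrt{2\delta}$. Translations fix $w_s$, so they are cheap for $v_s$. As $M$ normalizes the translations, they are also cheap for $\bar Sv_s=M^{-1}v_{s+1}$ when $s\le2$.

By \eqref{eq:rules}, for $s\le2$ the maps $\bar S^{-1}\tau_K\bar S$ are cheap for $v_s$, and the maps $\bar S\tau_K\bar S^{-1}$ are cheap for $\bar Sv_s$. Given a layer of short permutations, pad the $c$ products with identities so that they all alternate in the same way between translations and conjugated translations. Since the characters of $K$ can be chosen separately, the layer is a product of $O(1)$ cheap maps. Finally take $v=v_1$, so that $M^{-1}v=\bar Sv_0$, $u=\bar Sv_1$ and $Mu=v_2$.
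\end{proof}

To prove Theorem~\ref{thm:gap}, we fix $v$ and $u$ as in the lemma and show that $\eta=\Omega(1)$.

\section{Arithmetic with the inverse S-box}\label{sec:arith}

In this section $S$ is the inverse S-box and $M$ has no zero entry. We write $\omega$ for the transposition of $0$ and $1$ in $\Sigma$. It commutes with $S$ and with adding $1$.

\subsection{One character}

\begin{lemma}\label{lem:short}
The following permutations of $\Sigma$ are short: $J=S\omega$, every multiplication by a nonzero constant, and every product of two transpositions.
\end{lemma}
\begin{proof}
Translations of $\Sigma$ are even. The map $S$ consists of $2^{b-1}-1$ transpositions, so it is odd. Hence a word in translations and $S$ that represents an even permutation contains an even number of letters $S$, and can be regrouped as a word in $T\cup STS$. All the listed permutations are even, the multiplications because they have odd order. It therefore suffices to write them as words of bounded length in translations and $S$.

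For $a\ne0$ let $J_a=\tau_aS\tau_{1/a}S\tau_a$. Direct computation shows that $J_a$ swaps $0$ and $a$, and maps every other $x$ to $a^2/x$. In particular $J=J_1$ and $\omega=SJ_1$. Moreover, $J_aS$ is multiplication by $a^2$ followed by the transposition $(0\ a)$.

Choose $z\notin\{0,1,1/a,1+1/a\}$. Then $J_aS\tau_z$ maps $\{0,1\}$ to a pair with sum $a^2$, and one more translation takes it to any pair with that sum. Every element of $\Sigma$ is a square, so every transposition is conjugate to $\omega$ by a word of bounded length. Finally, multiplication by $a^2$ equals $(0\ a)J_aS$.
\end{proof}

By Lemma~\ref{lem:slow} and \eqref{eq:rules}, for every diagonal matrix $D$,
\begin{equation}\label{eq:tori}
D\text{ and }MDM^{-1}\text{ are cheap for }v,\qquad D\text{ and }M^{-1}DM\text{ are cheap for }u .
\end{equation}

\subsection{Linear gates}

\begin{lemma}\label{lem:transvection}
Let $m,\ell\in\Sigma^c$ satisfy $\ell^\top m=1$, and let $Q(\alpha)=I+\alpha m\ell^\top$ for $\alpha\ne1$. If $m_i\ne0$, then for some $\kappa\ne0$ the row gate $x_i\pe\kappa\sum_{l\ne i}\ell_lx_l$ is a product of $O(1)$ diagonal matrices and matrices $Q(\alpha)$.
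\end{lemma}
\begin{proof}
The matrices $Q(\alpha)$ form a group. Let $e$ be the $i$th unit vector and let $\theta=m_i\ell_i$. Choose $\alpha\notin\{0,1\}$ with $\alpha\theta\ne1$. Then choose $\beta\notin\{0,1\}$ such that
\[
\mu=1+\beta(1+\alpha\theta)\notin\{0,\alpha,\alpha+1\}.
\]
At most five values of $\beta$ are excluded, and $|\Sigma|\ge8$. Let $\alpha'=\alpha/(\mu+\alpha)$, and note that $\alpha'\notin\{1,\alpha\}$. Put $D=I+\beta ee^\top$ and $g=Q(\alpha')DQ(\alpha)$. With $\mu'=1+\beta(1+\alpha'\theta)$, multiplying out gives
\begin{align*}
ge&=\mu e+\ell_i\bigl(\alpha+\alpha'(\mu+\alpha)\bigr)m,\\
e^\top g&=\mu'e^\top+m_i\bigl(\alpha'+\alpha(\mu'+\alpha')\bigr)\ell^\top .
\end{align*}
The first large bracket is zero by the choice of $\alpha'$. The two large brackets sum to $\beta(\alpha+\alpha')$, so the second is nonzero. Consequently
\[
g^{-1}Dg=I+(\beta/\mu)\,e\,(e^\top g)
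\]
differs from $I$ only in row $i$. The diagonal entry of that row is $1+\beta$, because $e^\top ge=\mu$. Its other entries are those of $\ell$ times a nonzero constant. Thus $D^{-1}g^{-1}Dg$ is the required gate.
\end{proof}

\begin{lemma}\label{lem:linear}
Row gates are cheap for $u$, and column gates are cheap for $v$. Invertible affine maps over $\Sigma$ that involve at most three characters are cheap for both.
\end{lemma}
\begin{proof}
Fix $i$ and choose $j$ with $(M^{-1})_{ij}\ne0$. Let $m$ be column $j$ of $M^{-1}$, and let $\ell^\top$ be row $j$ of $M$. Then each $Q(\alpha)$ has the form $M^{-1}DM$. By \eqref{eq:tori} and Lemma~\ref{lem:transvection}, some row gate with target $i$ and no zero coefficient is cheap for $u$. Conjugating by diagonal matrices gives all such gates, and any row gate with target $i$ is a product of two of them.

For $v$, choose $j$ with $(M^{-1})_{ji}\ne0$. Let $m^\top$ be row $j$ of $M^{-1}$, and let $\ell$ be column $j$ of $M$. Now $Q(\alpha)^\top$ has the form $MDM^{-1}$. Transposing the product from Lemma~\ref{lem:transvection} gives a cheap column gate with source $i$ and no zero coefficient, and we finish as before.

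The gates $x_i\pe ax_j$ are both row and column gates. An invertible affine map on three characters is a product of $O(1)$ such gates, diagonal matrices and translations.
\end{proof}

\subsection{Multiplication}

Hua's identity expresses a product through inversions, but it fails when zero is inverted. For large $t$ we cannot ignore these failures. We make them cancel in pairs.

\begin{lemma}\label{lem:product}
Product gates are cheap for $u$.
\end{lemma}
\begin{proof}
Denote three distinct characters by $x,y,z$. Call $F:\Sigma^2\to\Sigma$ \emph{available} if $y\pe F(x,z)$ is cheap for $u$. Affine functions are available. So are linear combinations of $O(1)$ available functions, since we can conjugate by a scaling of $y$. Conjugation also lets us precompose an available function with any cheap permutation of $(x,z)$.

The gate $x\pe z$ is cheap for $v$, so its conjugate by $\bar S$ is cheap for $u$. This conjugate replaces $x$ by
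\[
p(x,z)=S\bigl(S(x)+S(z)\bigr).
\]
Hence $p$ is available, and so is $F_{a,a'}(x,z)=p(x+az,x+a'z)/(a+a')$ for $a\ne a'$. This function vanishes when $z=0$. For $z\ne0$ and $s=x/z$,
\[
F_{a,a'}(x,z)=z\left(\frac{(s+a)(s+a')}{(a+a')^2}+[s=a]+[s=a']\right),
\]
where $[\cdot]\in\{0,1\}$ is the indicator.

Choose $\theta\in\Sigma$ with $\theta^4\ne\theta$, and sum over the three pairs $\{a,a'\}\subset\{0,1,\theta\}$. Each indicator occurs twice and cancels. Let
\[
\kappa=\sum_{\{a,a'\}}\frac1{a+a'}=\frac{\theta^2+\theta+1}{\theta^2+\theta}\ne0 .
\]
After removing a constant multiple of $z$, the sum is
\[
F(x,z)=\kappa^2x^2S(z)+\kappa x\,[z\ne0].
\]
Now $F(\theta x,z)+\theta F(x,z)=\kappa^2(\theta^2+\theta)x^2S(z)$, so $x^2S(z)$ is available. Precomposing with $J$ on $z$ shows that $x^2\omega(z)$ is available, and therefore so is
\[
x^2\,\omega\!\left(\frac{z+a}{a+a'}\right)=x^2\left(\frac{z+a}{a+a'}+[z=a]+[z=a']\right).
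\]
Summing over the same three pairs gives $x^2(\kappa z+\kappa')$ for a constant $\kappa'$. An affine substitution in $z$ gives $x^2z$.
\end{proof}

\section{Zero-sets and derived characters}\label{sec:tornado}

We now pass from arithmetic to arbitrary tables. This section and the next do not depend on $S$ or $M$, apart from the concluding proof in Section~\ref{sec:proof}.

\begin{proposition}\label{prop:tables}
Let $w\in\cH_t$ be a unit vector for which translations, diagonal matrices, row gates and product gates are cheap. Then all lookups are cheap for $w$.
\end{proposition}

Fix any two positions as accumulators, and write a block as $(x,y,z)$ with $x\in\Sigma^{c-2}$ and $y,z\in\Sigma$.

\subsection{The depth of a zero-set}

A \emph{weighted set} is a function $\zeta:\Sigma^{c-2}\to\Sigma$. For $f:\Sigma^{c-2}\to\Sigma$, let $\langle\zeta,f\rangle=\sum_x\zeta(x)f(x)$. We call $\zeta$ a \emph{zero-set for} a class of functions if $\langle\zeta,f\rangle=0$ for all $f$ in the class. With weights in $\{0,1\}$ and the class of simple tabulation functions, this is the notion used in \cite{BBKHT}.

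Let $\cF_d$ be the space of functions given by polynomials of total degree at most $d$ in $x_1^2,\dots,x_{c-2}^2$. The derived character $\tilde x_d$ of \eqref{eq:derived} lies in $\cF_d$. The \emph{depth} $d(\zeta)$ is the least $d\ge0$ such that $\zeta$ is not a zero-set for $\cF_d$, with $d(0)=\infty$. Squaring permutes $\Sigma$, so every function lies in some $\cF_d$. Hence every nonzero $\zeta$ has finite depth.

\begin{lemma}\label{lem:survive}
Suppose that $\zeta\ne0$ and $1\le d(\zeta)\le d(\xi)$. For uniformly random $h\in\cF_1$,
\[
\Pr[d(\xi+h\zeta)<d(\zeta)]\ge1-1/|\Sigma| .
\]
\end{lemma}
\begin{proof}
Let $d=d(\zeta)$. Some monomial of degree $d$ pairs with $\zeta$ to a nonzero value. Write it as $x_j^2f$ with $f\in\cF_{d-1}$. As $\langle\xi,f\rangle=0$, we have $\langle\xi+h\zeta,f\rangle=\langle\zeta,hf\rangle$. This is a nonzero $\Sigma$-linear function of $h$, so it vanishes with probability $1/|\Sigma|$. If it does not vanish, then $d(\xi+h\zeta)\le d-1$.
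\end{proof}

\subsection{Proof of Proposition~\ref{prop:tables}}

Let $G$ be the abelian group of all maps
\[
g_{f,f'}:(x,y,z)\mapsto(x,\,y+f(x),\,z+f'(x)).
\]
Decompose $w$ orthogonally as $\sum_{\zeta,\xi}w_{\zeta,\xi}$, where $g_{f,f'}$ multiplies $w_{\zeta,\xi}$ by $(-1)^{\Tr(\langle\zeta,f\rangle+\langle\xi,f'\rangle)}$. Here $\Tr:\Sigma\to\bF_2$ is the trace. For a set $\Omega$ of pairs $(\zeta,\xi)$, let $w_\Omega$ be the sum of the corresponding components. We will show that $\norm{w-w_{0,0}}=O(\eta)$. Since $G$ fixes $w_{0,0}$, this makes $G$ cheap. Every lookup lies in $G$ for some choice of the accumulators.

\paragraph{One derived character.}
For $h\in\cF_1$, let $U_h$ be the gate $y\pe h(x)z$. It is cheap. Indeed, $h(x)=a_0+\lambda(x)^2$ for a linear form $\lambda$. The part $y\pe a_0z$ is a row gate. If $\lambda\ne0$, then a scaling and a row gate place $\lambda(x)$ in one character of $x$. We then apply a product gate and undo the linear map.

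We have $U_hg_{f,f'}U_h=g_{f+hf',f'}$, which is one step of \eqref{eq:derived}. It follows that $U_h$ carries the eigenspace of $(\zeta,\xi)$ onto that of $(\zeta,\xi+h\zeta)$. If this map on pairs sends $\Omega$ into $\Omega'$, then
\begin{equation}\label{eq:transport}
\norm{w_\Omega}\le\norm{(U_hw)_{\Omega'}}\le\norm{w_{\Omega'}}+O(\eta).
\end{equation}
The same holds with the two accumulators exchanged.

\paragraph{Comparing masses.}
Partition the pairs other than $(0,0)$ into
\[
\Omega_<=\{d(\zeta)<d(\xi)\},\qquad\Omega_==\{d(\zeta)=d(\xi)<\infty\},\qquad\Omega_>=\{d(\zeta)>d(\xi)\}.
\]
Let $a_<$, $a_=$ and $a_>$ be the norms of the three corresponding parts of $w$. By symmetry we may assume $a_>\le a_<$. Put $s=\sqrt{a_<^2+a_=^2}$.

For the constant function $h=1$, the map on pairs sends $\Omega_<$ into $\Omega_=$. So $a_<\le a_=+O(\eta)$ by \eqref{eq:transport}, and therefore
\begin{equation}\label{eq:upper}
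a_>\le a_<\le\frac{a_<+a_=}2+O(\eta)\le\frac s{\sqrt2}+O(\eta).
\end{equation}

Let $\Omega_0$ consist of the pairs in which $\zeta$ or $\xi$ has depth zero. The average of $g_{f,f'}$ over constant $f,f'$ maps $w$ to $w-w_{\Omega_0}$. These maps are translations, so $\norm{w_{\Omega_0}}=O(\eta)$.

Let $\Omega=(\Omega_<\cup\Omega_=)\setminus\Omega_0$, so that $\norm{w_\Omega}\ge s-O(\eta)$. By Lemma~\ref{lem:survive}, a random $h$ sends each pair of $\Omega$ into $\Omega_>$ with probability at least $7/8$. Hence some fixed $h$ does so for a subset of $\Omega$ that carries at least $7/8$ of $\norm{w_\Omega}^2$. By \eqref{eq:transport},
\begin{equation}\label{eq:lower}
a_>\ge\sqrt{7/8}\;s-O(\eta).
\end{equation}
As $7/8>1/2$, inequalities \eqref{eq:upper} and \eqref{eq:lower} force $s=O(\eta)$, and then $a_>=O(\eta)$. Thus $\norm{w-w_{0,0}}=O(\eta)$. \qed

\section{From lookups to full randomness}\label{sec:full}

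\begin{proposition}\label{prop:full}
Let $t\le N-2$, and let $w\in\cH_t$ be a unit vector for which Boolean lookups and column gates are cheap. Then $\eta=\Omega(1)$.
\end{proposition}

We fix an $\bF_2$-basis of $\Sigma$ and view blocks as $n$-bit strings. For a bit position $y$ and a set $X$ of bit positions, we write $x[y]$ and $x[X]$ for the corresponding parts of $x$. Cheap means cheap for $w$ until the proposition is proved.

\subsection{Wide lookups}

\begin{lemma}\label{lem:wide}
Let $X,Y$ partition the bit positions, with $|Y|\ge3$. Then $x[Y]\pe f(x[X])$ is cheap for every $f:\bF_2^X\to\bF_2^Y$.
\end{lemma}
\begin{proof}
Adding one bit to a bit of another character is a Boolean lookup, and three such gates swap the two bits. Two bits of the same character can be swapped by way of a bit in another character. So all swaps of two bits are cheap.

\emph{Reading many bits.} Call a set $Z$ of bits \emph{readable} if $x[y]\pe f(x[Z])$ is cheap for all $f:\bF_2^Z\to\bF_2$ and $y\notin Z$. Because of the swaps, it is enough to check one $y$. Any set contained in $c-2$ characters is thus readable. By swaps, so is any pair of bits, which means that Toffoli gates are cheap.

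Let $Z,Z'$ be disjoint and readable, and let $y,z,z'$ be three bits outside both. Conjugate the Toffoli gate $x[y]\pe x[z]x[z']$ by neither, one, or both of the gates $x[z]\pe f(x[Z])$ and $x[z']\pe f'(x[Z'])$. The product of the four results is
\[
x[y]\pe f(x[Z])\,f'(x[Z']).
\]
A Boolean function of $x[Z\cup Z']$ is a matrix indexed by $\bF_2^Z\times\bF_2^{Z'}$, and we have just obtained those of rank at most one. By Lemma~\ref{lem:bias}, $Z\cup Z'$ is readable.

Apply this twice, to unite the first $c-2$ characters, character $c-1$, and all but three bits of character $c$. After at most three swaps, we see that every set missing at least three bits is readable. In particular, $X$ is readable.

\emph{Writing many bits.} Let $z$ be a bit and $\mathbf a=(a_1,\dots,a_c)$ a block with $\mathbf a[z]=0$. We claim that the \emph{fan-out} $x\mapsto x+x[z]\,\mathbf a$ is cheap. Say that $z$ lies in character $i$, and fix $l\ne i$. We add the three parts of $\mathbf a$ separately. Adding $x[z]a_l$ to character $l$ is a Boolean lookup. So is adding $x[z]a_i$ to character $i$, once $z$ has been temporarily swapped into character $l$. The remaining part is the commutator of the Boolean lookup $x_l\pe x[z]\cdot1$ with the column gate that performs $x_j\pe a_jx_l$ for all $j\notin\{i,l\}$.

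Now let $\mathbf a\ne0$ be supported on $Y$, and pick $z$ with $\mathbf a[z]=1$. Conjugate $x[z]\pe f(x[X])$ by the fan-out from $z$ to the other nonzero bits of $\mathbf a$. The result is $x[Y]\pe f(x[X])\,\mathbf a[Y]$, for any Boolean $f$. These are the elements of rank at most one among the functions $\bF_2^X\to\bF_2^Y$, viewed as matrices indexed by $\bF_2^X\times Y$. Lemma~\ref{lem:bias} finishes the proof.
\end{proof}

\subsection{Twisting four long characters}

Assume $n\ge12$, and split the bits into four sets $Y_1,\dots,Y_4$ whose sizes differ by at most one. A \emph{twist} of $Y_i$ adds to $x[Y_i]$ an entry of a fresh fully random table, indexed by the other three parts. Let $\pi$ consist of seven twists, of the parts $2,3,4,1,2,3,4$ in this order. This is an unbalanced Feistel network, and the next lemma is a standard argument for such networks; compare \cite{NR,HR}. Every outcome of $\pi$ is even, and it is cheap by Lemma~\ref{lem:wide}. Put $\eps_j=8jN^{-3/4}$.

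\begin{lemma}\label{lem:couple}
Let $x^1,\dots,x^j$ be distinct blocks. We can couple $\pi$ with a uniform block $y$ that is independent of $(\pi(x^1),\dots,\pi(x^{j-1}))$, in such a way that $\Pr[\pi(x^j)\ne y]\le\eps_j$.
\end{lemma}
\begin{proof}
Suppose two distinct blocks enter a twist of $Y_i$. They agree on $Y_i$ afterwards with probability at most $2^{-|Y_i|}$. Indeed, either they use different table entries, or they differ on $Y_i$ and keep that difference. To use the same entry in one of the last four twists, they must have been left in agreement by each of the three preceding twists. This has probability at most $2N^{-3/4}$. So, except with probability $\eps_j$, the block $x^j$ shares no entry with another block in the last four twists.

Reveal first all entries used by $x^1,\dots,x^{j-1}$, and those used by $x^j$ in the first three twists. Draw $y$ independently. Whenever $x^j$ meets an unrevealed entry in one of the last four twists, say that of $Y_i$, set the entry so that the part becomes $y[Y_i]$. This gives the tables the right distribution, and $\pi(x^j)=y$ if all four entries were unrevealed.
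\end{proof}

Let $A$ be the average of the operator $\pi$. Below, $o(1)$ refers to $N\to\infty$.

\begin{lemma}\label{lem:few}
For $t_0=\lfloor N^{0.7}\rfloor$, the norm of $A$ on $\cH_{t_0}$ is $o(1)$.
\end{lemma}
\begin{proof}
Let $\cB_j\subseteq\cH_j$ consist of the functions that sum to zero over the last entry, for every value of the other entries. Its orthogonal complement consists of the functions that ignore the last entry. So, as a representation, $\cH_{t_0}$ is the orthogonal sum of $\cB_1,\dots,\cB_{t_0}$.

Let $\phi\in\cB_j$, extended by zero to tuples with repetitions. We have $(A^*\phi)(\mathbf x)=\E\,\phi(\pi\mathbf x)$. If $\pi(x^j)$ is replaced by the block $y$ of Lemma~\ref{lem:couple}, this expectation becomes zero. Hence $\norm{A^*\phi}_\infty\le2\eps_j\norm\phi_\infty$. Since $A$ does not increase the maximum norm, every eigenvalue of $AA^*$ on $\cB_j$ is at most $2\eps_j$. Thus $\norm A\le\sqrt{2\eps_{t_0}}=o(1)$.
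\end{proof}

\begin{lemma}\label{lem:class}
Let $N$ be large enough and $m=8\lfloor N^{1/3}/8\rfloor$. Every involution that moves exactly $m$ blocks is cheap.
\end{lemma}
\begin{proof}
One such involution $\sigma_0$ comes from Lemma~\ref{lem:wide} with $|Y|=3$, by taking $f$ nonzero at exactly $m/8$ arguments.

Apply Lemma~\ref{lem:couple} for $j=1,\dots,m$. It shows that $\pi$ maps any tuple of $m$ distinct blocks to within statistical distance $m\eps_m=o(1)$ of the uniform distribution on all $N^m$ tuples. Every such tuple therefore has more than $N^m/2$ possible images, and any two have a common image. So any such tuple is mapped to any other by a cheap permutation $g=\pi'^{-1}\pi$. Given an involution $\sigma$ that moves $m$ blocks, choose $g$ to map the transposed pairs of $\sigma_0$ to those of $\sigma$. Then $\sigma=g\sigma_0g^{-1}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:full}}

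We use the following facts about the symmetric group on $N$ points \cite{Sagan}. Its irreducible representations $\rho_\lambda$ are real and are indexed by the partitions $\lambda$ of $N$. By Young's rule, those that occur in $\cH_t$ are exactly those with $N-t\le\lambda_1<N$. The conjugate partition $\lambda'$ gives $\rho_\lambda$ multiplied by the sign. We also use the following bound.

\begin{theorem}[Roichman \cite{Roichman}]\label{thm:roichman}
There are constants $0<q_0<1$ and $\beta_0>0$ such that, for all $N>4$, all partitions $\lambda$ of $N$, and all permutations $\sigma$ that move exactly $m$ points,
\[
\frac{|\operatorname{trace}\rho_\lambda(\sigma)|}{\dim\rho_\lambda}\le\max\left\{\frac{\lambda_1}N,\frac{\lambda'_1}N,q_0\right\}^{\beta_0m}.
\]
\end{theorem}

Let $B$ be the average of the involutions in Lemma~\ref{lem:class}. They form a conjugacy class, so $B$ acts in $\rho_\lambda$ as the scalar $\operatorname{trace}\rho_\lambda(\sigma_0)/\dim\rho_\lambda$. Consider any $\lambda$ that occurs in $\cH_t$. As $t\le N-2$, we have both $\lambda_1<N$ and $\lambda'_1<N$. There are three cases.
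\begin{itemize}
\item If $\lambda_1\ge N-t_0$, then $\lambda$ occurs in $\cH_{t_0}$, and $A$ has norm $o(1)$ in $\rho_\lambda$ by Lemma~\ref{lem:few}.
\item If $\lambda'_1\ge N-t_0$, the same holds for $\lambda'$. It then holds for $\lambda$, since $\pi$ is always even.
\item Otherwise, $B$ has norm at most $\max\{1-t_0/N,q_0\}^{\beta_0m}$ in $\rho_\lambda$ by Theorem~\ref{thm:roichman}. This is $o(1)$, because $mt_0/N=\Theta(N^{1/30})$.
\end{itemize}
Both operators have norm at most one. So there is an absolute constant $n_0$ such that $\norm{BA}\le1/2$ on $\cH_t$ when $n\ge n_0$. But $BA$ is an average of cheap permutations, and hence
\[
1/2\le\norm{BAw-w}=O(\eta).
\]

For $n<n_0$, we use that the NOT, controlled-NOT and Toffoli gates generate all even permutations of $\{0,1\}^n$ \cite{SPMH}. These gates are cheap by Lemma~\ref{lem:wide}. As $n$ is bounded, all even permutations are cheap. They act transitively on the tuples of $t\le N-2$ distinct blocks, so their average maps $w$ to zero. Again $\eta=\Omega(1)$. \qed

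\subsection{Proof of Theorem~\ref{thm:gap}}\label{sec:proof}

We may assume $\norm{W_3}=1-\delta>0$, and we take $v$, $u$ and $\eta=\sqrt\delta$ from Lemma~\ref{lem:slow}. By Section~\ref{sec:arith} and Proposition~\ref{prop:tables}, all lookups are cheap for $u$. The column gates are cheap for $v$, so we move the Boolean lookups over to $v$.

Let $g$ be a lookup $x_i\pe f(x_I)$ with values in $\{0,1\}$. Its conjugate $\bar Sg\bar S^{-1}$ changes only $x_i$, which becomes
\[
S\bigl(S(x_i)+f((\bar Sx)_I)\bigr)=J\bigl(J(x_i)+f((\bar Sx)_I)\bigr).
\]
The equality holds because $\omega$ commutes with $S$ and with adding $1$. The right-hand side describes a lookup conjugated by the short involution $J$ on character $i$, so it is cheap for $u$. By \eqref{eq:rules}, $g$ is cheap for $v$. Conjugating by a scaling of $x_i$ gives all Boolean lookups.

Proposition~\ref{prop:full}, applied to $v$, now gives $\delta=\eta^2=\Omega(1)$. \qed

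\section{Other S-boxes and sparse mixing}\label{sec:sparse}

In this section, hidden constants may depend on $b$.

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Since $T$ and $S^{-1}TS$ generate $\Alt(\Sigma)$, so do their conjugates $STS^{-1}$ and $T$. Every even permutation of $\Sigma$ is therefore short. We may assume $\norm{W_3}=1-\delta>0$. Take $v$, $u$ and $\eta$ from Lemma~\ref{lem:slow}. Then \eqref{eq:tori} holds.

\emph{Gates along an arc.} Let $l\to i$ be an arc with witness $j$ in \eqref{eq:arcs}. Under the first condition, apply Lemma~\ref{lem:transvection} with $m$ equal to column $j$ of $M$ and $\ell^\top$ equal to row $j$ of $M^{-1}$. Under the second, exchange $M$ and $M^{-1}$. We get a row gate with target $i$ and a nonzero coefficient of $x_l$, cheap for $v$ in the first case and for $u$ in the second. Multiplying it by its conjugate under a nontrivial scaling of $x_l$ cancels all other coefficients. After a further scaling, $x_i\pe x_l$ is cheap for the same vector.

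A \emph{controlled gate} from $l$ to $i$ replaces $x_i$ by $\sigma_{x_l}(x_i)$, where the $\sigma_a\in\Alt(\Sigma)$ are arbitrary. Maurer and Rhodes \cite{MR} proved that every function from a finite nonabelian simple group to itself is given by a word in one variable and constants. Apply this to a function on $\Alt(\Sigma)$ that maps $\tau_a$ to $\sigma_a$ for every $a$. It shows that each controlled gate from $l$ to $i$ is a product of $O(1)$ gates $x_i\pe x_l$ and even permutations of character $i$. The family of controlled gates from $l$ to $i$ is preserved under conjugation by $\bar S$. Hence it is cheap for $v$ if it is cheap for $u$. So all controlled gates along arcs are cheap for $v$.

\emph{Gates along a path.} For distinct $i,j,l$, the commutator of $x_j\pe x_l$ and $x_i\pe ax_j$ is $x_i\pe ax_l$. Halving a shortest path recursively, we write any gate $x_i\pe ax_l$ as a product of at most $4^{\lceil\log_2c\rceil}=O(c^2)$ gates along arcs. By Maurer--Rhodes again, every controlled gate moves $v$ by $O(c^2\eta)$. This includes all gates $x_i\pe f(x_l)$. Row and column gates move $v$ by $O(c^3\eta)$.

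\emph{Products.} For $\theta\in\Sigma$, put
\[
F_\theta(x,z)=(x+\theta z)^3+x^3+(\theta z)^3=\theta x^2z+\theta^2xz^2 .
\]
Any multiple of $F_\theta$ can be added to a third character by $O(1)$ controlled gates. For $\theta\notin\{0,1\}$ we have $F_\theta+\theta^2F_1=(\theta+\theta^2)x^2z$, so product gates move $v$ by $O(c^2\eta)$.

Propositions~\ref{prop:tables} and~\ref{prop:full} now apply to $v$, with $c^3\eta$ in place of $\eta$. They give $\delta=\eta^2=\Omega(c^{-6})$, and \eqref{eq:pointwise} completes the proof.
\end{proof}

\paragraph{The AES round function.}
The inverse S-box is generating by Lemma~\ref{lem:short}. The AES S-box is the inverse followed by an $\bF_2$-affine bijection \cite{DR}. This bijection normalizes $T$, so $S^{-1}TS$ is unchanged and the AES S-box is generating too.

The AES matrix rotates row $i$ of the state by $i$ places, for $i=0,\dots,3$. It then multiplies each column by a $4\times4$ matrix that, like its inverse, has no zero entry. The first condition in \eqref{eq:arcs} joins any two bytes of one column, in both directions. The second joins any two bytes that the rotation brings into one column, and so it joins each column to the next. The matrix is therefore connected for any number of columns.

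\section{Lower bound}\label{sec:lower}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Fix a tuple $\mathbf x$ of $t$ distinct blocks. Since $\eps<1$, every tuple of $t$ distinct blocks is a possible image of $\mathbf x$. There are $N^{r+1}$ choices of round keys, so
\[
N^{r+1}\ge N^{\underline t}\ge(N!)^{t/N}\ge(N/e)^t\ge2^{(n-2)t}.
\]
This gives $r+1\ge(1-2/n)t$.

Translations are even, so the sign of $E_r$ does not depend on the round keys. For $t\ge N-1$, the image of $\mathbf x$ determines the whole permutation, and at most half of the tuples can occur. Hence $t\le N-2$.
\end{proof}

\end{document}
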